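\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ee}{\boldsymbol{e}}
\newcommand{\ep}{\boldsymbol{e}_p}
\newcommand{\bit}{\operatorname{bit}}
\newcommand{\wh}{\widehat}

\title{Repairing Reed-Solomon Codes over Prime Fields:\\ One Bit per Node, and the Limit on the Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
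\maketitle

\begin{abstract}
This paper studies which Reed-Solomon (RS) codes over a prime field $\Fp$ can be repaired with a constant number of bits from each node. For every fixed dimension, we give an explicit and efficient scheme that downloads \emph{one} bit from each of $O(\log p)$ nodes, which is optimal up to a constant factor. The scheme of Con, Shutty, Tamo, and Wootters handles dimension $3$ with three bits from each of about $\exp((\ln p)^{2/3}(\ln\ln p)^{1/3})$ nodes.

Our main result is that such repair is impossible at \emph{every} constant rate. In fact, if $k/n$ is bounded below, then the best attack on $k$-out-of-$n$ Shamir's Secret Sharing over a prime field that leaks $B=O(1)$ bits per share has advantage $\big(\frac{2^B}{\pi}\sin\frac{\pi}{2^B}+o(1)\big)^k$, for all evaluation points. This proves the conjecture of Benhamouda, Degwekar, Ishai, and Rabin on Shamir's scheme, which was known for rates at least $0.489$, and it determines the optimal exponent.
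\end{abstract}

\section{Introduction}

A storage system based on a Reed-Solomon (RS) code places the values of a low-degree polynomial on different nodes. When a node fails, its value has to be rebuilt from messages sent by the others. The study of how short these messages can be goes back to Dimakis et al.\ \cite{DGWWR}.

\begin{defi}
Let $p$ be a prime, let $\alpha_1,\dots,\alpha_n\in\Fp$ be distinct, and let $k<n$. The $[n,k]_p$ \emph{RS code} with these evaluation points consists of the vectors $(f(\alpha_1),\dots,f(\alpha_n))$ with $f\in\Fp[X]$ and $\deg f<k$. Its \emph{rate} is $k/n$, and it is \emph{full-length} if $n=p$.
\end{defi}

A \emph{repair scheme} for node $\ell$ with $B$ bits per node is a family of functions $\tau_i:\Fp\to\{0,1\}^B$, $i\ne\ell$, such that the messages $\tau_i(f(\alpha_i))$ determine $f(\alpha_\ell)$ for every $f$ of degree less than $k$. It is a \emph{decoding scheme} if the messages determine $f$.

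\subsection{Repairing Reed-Solomon Codes over Prime Fields}

Over fields of characteristic two, one bit per node suffices to repair full-length codes of rate $1/2$ \cite{GW}. These schemes rely on subfields. For prime fields, Con, Shutty, Tamo, and Wootters \cite{CSTW} used exponential sums to build two explicit schemes with a constant number of bits per node; see Table~\ref{tab}. They also showed by a random construction that dimension $\Omega(n/\log p)$ is attainable. They left open the efficient computation of the lost symbol, and the largest rate at which a constant number of bits per node is enough.

The last question is closely tied to secret sharing. A repair scheme is an attack on Shamir's Secret Sharing Scheme (SSS) in which every party leaks a few bits. Benhamouda, Degwekar, Ishai, and Rabin \cite{BDIR} conjectured that over prime fields Shamir's SSS withstands one-bit leakage at every constant rate.

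\begin{table}[ht]
\centering\small
\begin{tabular}{||l|l|c|l||}
\hline
& RS code & Bits per node & Remarks\\ \hline\hline
\cite[Theorem 3.3]{CSTW} & $k=3$, $\;2e^{(\ln p)^{2/3}(\ln\ln p)^{1/3}}\le n-1\le\sqrt p$ & $3$ & Repair\\ \hline
Theorem \ref{thm:short} & any fixed $k$, $\;C_k\log p\le n\le p$ & $1$ & Efficient repair\\ \hline\hline
\cite[Theorem 4.5]{CSTW} & $n=p$, $\;k=O(\sqrt p)$ & $3$ & Decoding, $O(\sqrt p)$ nodes silent\\ \hline
Theorem \ref{thm:full} & $n=p$, $\;k=O_\epsilon(\sqrt p)$ & $1$ & Decoding, $(\frac12-\epsilon)p$ nodes silent\\ \hline\hline
\cite{Ng26,SW} & $k\ge(\frac12+\epsilon)n$ & any constant & Impossible\\ \hline
\cite{ZWK} & $k\ge0.489n$ & $1$ & Impossible\\ \hline
Theorem \ref{thm:main} & $k\ge\epsilon n$ & any constant & Impossible\\ \hline
\end{tabular}
\caption{Comparison with earlier work. Here $\epsilon>0$ is any constant. The schemes are explicit, and the impossibility results hold for all evaluation points and all large $n$.}
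\label{tab}
\end{table}

\subsection{Our Results}

Our first result improves the repair scheme of \cite{CSTW} in the number of bits, the dimension, and the length, and it comes with an efficient algorithm. Since the lost symbol carries $\log p$ bits, the number of nodes is optimal up to the constant.

\begin{thm*}[informal, see Theorem \ref{thm:short}]
For every fixed $k$ and $C_k\log p\le n\le p$, there is an explicit $[n,k]_p$ RS code in which any node can be repaired in time $\operatorname{poly}(\log p)$ from one bit of each of $O_k(\log p)$ other nodes.
\end{thm*}

The same idea turns the decoding scheme of \cite{CSTW} into a one-bit scheme in which almost half of the nodes may be silent (Theorem \ref{thm:full}). Our main result answers the question about the rate. Put
\[
\theta_B=\frac{2^B}{\pi}\sin\frac{\pi}{2^B}<1,\qquad\text{so that }\theta_1=2/\pi .
\]

\begin{thm*}[informal, see Theorem \ref{thm:main} and Corollary \ref{cor:main}]
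Fix $B\geq 1$ and $\rho>0$, and let $k\ge\rho n$. Over any prime field and for any evaluation points, the best advantage in distinguishing two secrets of Shamir's SSS from $B$ bits per share is $(\theta_B+o(1))^k$. In particular, RS codes over prime fields can be repaired with a constant number of bits per node only if $k=o(n)$.
\end{thm*}

The constant $\theta_B$ is attained by a simple attack on $k$ of the shares. Thus the other $n-k$ shares do not improve the exponent, even when they are the vast majority.

\subsection{Related Work}

\paragraph{Low-bandwidth repair for distributed storage.}
Nonlinear repair over prime fields was introduced by Con and Tamo \cite{CT}, whose messages grow with $p$. Boudgoust and Simkin \cite{BS} attack linear secret sharing with $\log k+O(1)$ bits per share by scaling each share by its reconstruction coefficient and rounding. Theorem~\ref{thm:short} uses this step, with a block of one-bit nodes in place of each share. Recovery of a polynomial from approximate values on a short interval was studied in \cite{GRST}. Kopparty \cite{Kop} efficiently recovers polynomials of degree $o(\sqrt p)$, up to square factors, from noisy values of the quadratic character. Theorem~\ref{thm:full} is an elementary result in the same range.

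\paragraph{Leakage-Resilient Secret Sharing.}
In Shamir's SSS with threshold $k$, a secret $s$ is shared by choosing a uniform polynomial $f$ of degree less than $k$ with $f(0)=s$, and giving $f(\alpha_i)$ to party $i$. The points $\alpha_i$ are distinct and nonzero. Resilience to one-bit leakage was first proved at rates close to $1$ \cite{BDIR}. A sequence of improvements reached $0.69$ \cite{KK} and then $0.668$ \cite{Kas}. Higher-order Fourier analysis was brought to the problem by Nguyen \cite{Ng24}.

Recently, Brakensiek et al.\ \cite{BCPZZ} and Jeronimo \cite{Jer} proved polynomial list-size bounds for RS codes over prime fields up to capacity. Using such bounds for the dual code, Nguyen \cite{Ng26} and Sun and Wootters \cite{SW} handled any constant number of bits above rate $1/2$, and one bit slightly below $1/2$. Zhang, Wang, and Kong \cite{ZWK} reached $0.489$ for one bit. Hwang, Maji, Shkredov, and Ye proved one-bit resilience at all constant rates for \emph{random} evaluation points (see \cite{SW}). In the other direction, Nielsen and Simkin \cite{NS} gave an attack for $k$ of order $n/\log p$.

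Like \cite{Ng26,SW}, we combine the Cauchy--Schwarz inequality with list recovery of the dual code. Those papers apply the two tools to different terms of a Fourier expansion. We use list recovery inside an induction on the degree, whose outline follows Gowers \cite{Gow}, to prove an inverse theorem in which only polynomial phases occur.

\subsection{Organization}
Section~\ref{sec:prelim} collects the tools. Sections~\ref{sec:short} and \ref{sec:full} contain the two schemes, and Section~\ref{sec:main} contains the main theorem. Section~\ref{sec:summary} lists what remains open. A list-recovery lemma is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

Write $[n]=\{1,\dots,n\}$, $\ee(t)=e^{2\pi\sqrt{-1}\,t}$ and $\ep(x)=\ee(x/p)$. For real $t$, let $\|t\|$ be its distance to $\mathbb Z$. Let $\bit(t)$ be $0$ if the fractional part of $t$ is less than $1/2$, and $1$ otherwise. A complex function is \emph{$1$-bounded} if its modulus is at most $1$. Inner products and $L^2$ norms on $\Fp$ use the uniform probability measure.

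Let $\cP_d$ be the space of polynomials over $\Fp$ of degree at most $d$ with zero constant term. For $\phi:\Fp\to\mathbb C$ and $P\in\cP_d$, put
\[
\wh\phi(P)=\E_x\,\phi(x)\ep(-P(x)),\qquad \|\phi\|_{(d)}=\max_{P\in\cP_d}|\wh\phi(P)| .
\]

\subsection{Exponential sum bounds}

\begin{thm}[Weil, {\cite[Theorem 5.38]{LN}}]
If $P\in\Fp[x]$ has degree $d$ with $1\le d<p$, then $|\E_x\ep(P(x))|\le(d-1)/\sqrt p$.
\end{thm}

It follows that a $1$-bounded function $\phi$ satisfies
\begin{equation}\label{eq:few}
\#\{P\in\cP_d:|\wh\phi(P)|\ge\gamma\}\le2/\gamma^2\qquad\text{if } d/\sqrt p\le\gamma^2/2 .
\end{equation}
Indeed, if there are $M$ such polynomials, then for suitable unit scalars $u_P$ we have $M^2\gamma^2\le\|\sum u_P\ep(P)\|_2^2\le M+M^2d/\sqrt p$.

\begin{thm}[Weyl, {\cite[Lemma 2.4]{Vau}}]
Let $k\ge2$, and let $F$ be a real polynomial of degree $k$ with leading coefficient $a/q$, where $\gcd(a,q)=1$. Then $|\E_{x\in[q]}\ee(F(x))|=O_k(q^{-2^{-k}})$.
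\end{thm}

\subsection{Products of sets in groups}

For subsets of a group, $YZ$ is the product set and $Y^j$ is the $j$-fold product set. We need the noncommutative Balog--Szemer\'edi--Gowers theorem and a theorem of Olson.

\begin{thm}[{\cite[Theorem 5.4]{Tao}}]\label{thm:bsg}
For every $c>0$ there is $K$ with the following property. Let $\Omega$ be a finite nonempty subset of a group in which $g_1^{-1}g_2=g_3^{-1}g_4$ has at least $c|\Omega|^3$ solutions. Then there are a set $H=H^{-1}$ and an element $y$ such that $|\Omega\cap Hy|\ge|\Omega|/K$ and $|H^j|\le K^j|\Omega|$ for all $j\ge1$.
\end{thm}

\begin{thm}[\cite{Ols}]\label{thm:olson}
Let $Y,Z$ be finite nonempty subsets of a group. Then either $|YZ|\ge|Y|+|Z|/2$, or $YZ$ is a union of left cosets of the subgroup generated by $Z^{-1}Z$.
\end{thm}

\subsection{List recovery}

For $D=1$, the next lemma is the list-recovery bound of Jeronimo \cite{Jer}, which builds on \cite{BCPZZ}. We need to allow unknown denominators, so Appendix~\ref{app} gives a full proof by the method of \cite{BCPZZ}.

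\begin{lem}\label{lem:LR}
For all $\rho\in(0,1)$ and $\ell\ge1$ there are $\sigma,A>0$ such that the following holds for large $n$ and every prime $p\ge n$. Let $\alpha_1,\dots,\alpha_n\in\Fp$ be distinct, and let $L_1,\dots,L_n\subseteq\Fp$ have size at most $\ell$. Then at most $n^A$ rational functions can be written as $N/D$ with $\deg N\le(1-\rho)n$, $\deg D\le\sigma n$, and $N(\alpha_i)\in D(\alpha_i)L_i$ for all $i$.
\end{lem}

\section{Repair schemes using Weyl's inequality}\label{sec:short}

In both of our schemes, a node adds a known monomial to its scaled symbol before rounding to one bit. The monomial has higher degree than the data, so no codeword can cancel it. The following lemma shows that a block of one-bit nodes can then imitate one node of high precision.

\begin{lem}\label{lem:block}
For all $k\ge2$ and $\epsilon>0$ there is a prime $q$ with the following property. If $F,F'$ are real polynomials of degree less than $k$ and
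\[
\bit\big(F(x)+x^k/q\big)=\bit\big(F'(x)+x^k/q\big)\qquad\text{for all }x\in[q],
\]
then $\|F(0)-F'(0)\|\le\epsilon$.
\end{lem}

\begin{proof}
Put $u(x)=F(x)+x^k/q$ and $v=F'-F$. Consider the continuous periodic functions
\[
\Psi(u,v)=\max\{0,-\sin(2\pi u)\sin(2\pi(u+v))\},\qquad\psi(v)=\int_0^1\Psi(u,v)\,du .
\]
We have $\psi(v)>0$ for $v\notin\mathbb Z$, and by hypothesis $\Psi(u(x),v(x))=0$ for all $x\in[q]$.

For fixed integers $a\ne0$ and $b$, Weyl's inequality gives $\E_{x\in[q]}\ee(au(x)+bv(x))=o(1)$ as the prime $q$ grows, uniformly in $F$ and $F'$. Approximating $\Psi$ uniformly by trigonometric polynomials, we get
\[
0=\E_x\Psi(u(x),v(x))=\E_x\psi(v(x))+o(1).
\]
Hence $\|v(x)\|\le2^{-k}\epsilon$ for all but $o(q)$ of the $x\in[q]$. For large $q$, there is therefore a positive integer $x\le q/k$ with $\|v(jx)\|\le2^{-k}\epsilon$ for all $j\in[k]$. Since $\deg v<k$, we have $v(0)=\sum_{j=1}^k(-1)^{j-1}\binom kjv(jx)$, and the claim follows.
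\end{proof}

\begin{thm}\label{thm:short}
For every $k\ge2$ there is $C_k$ such that the following holds for every prime $p$ and $C_k\log p\le n\le p$. In the $[n,k]_p$ RS code with evaluation points $0,1,\dots,n-1$, any node can be repaired by downloading one bit from each of at most $C_k\log p$ other nodes. The messages and the lost symbol can be computed in time $\operatorname{poly}(\log p)$.
\end{thm}

\begin{proof}
Take $q$ from Lemma~\ref{lem:block} with $\epsilon=1/(10k)$, put $J=\lceil\log p\rceil$, and let $\ell$ be the failed point. Provided that $n\ge q(k(J+1)+1)$, we can choose disjoint blocks of nodes $x_{j,s}+[q]$, for $0\le j\le J$ and $s\in[k]$, that avoid $\ell$. For each $j$, Lagrange interpolation gives $\lambda_{j,s}\in\Fp$ with $f(\ell)=\sum_s\lambda_{j,s}f(x_{j,s})$ whenever $\deg f<k$. For $x\in[q]$, node $x_{j,s}+x$ sends
\[
\bit\left(\frac{2^j\lambda_{j,s}f(x_{j,s}+x)}{p}+\frac{x^k}{q}\right).
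\]
Lift $2^j\lambda_{j,s}f(x_{j,s}+X)$ to $\mathbb Z[X]$ and divide it by $p$. Lemma~\ref{lem:block}, applied to this real polynomial, shows that the $q$ bits of the block determine $2^j\lambda_{j,s}f(x_{j,s})/p$ modulo $1$ to within $1/(10k)$. A rational estimate with error at most $1/(8k)$ can therefore be read from a table that depends only on $k$. Summing over $s$, we know $2^jz$ modulo $1$ to within $1/8$ for each $j$, where $z=f(\ell)/p$.

An estimate of $2^{j+1}z$ with error $\delta\le1/8$ leaves two candidates for $2^jz$. They differ by $1/2$, and one of them has error at most $\delta/2$. That one is within $3/16$ of our estimate of $2^jz$, and the other is not. Descending from $j=J$, we find $z$ to within $2^{-J}/8<1/(2p)$, which determines $f(\ell)$.
\end{proof}

\section{Repair scheme using the Weil bound}\label{sec:full}

For the full-length code, the Weil bound takes the place of Weyl's inequality.

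\begin{thm}\label{thm:full}
For every $\epsilon>0$ there is $c>0$ such that the following holds for $1\le k\le c\sqrt p$. In the full-length $[p,k]_p$ RS code, let node $x$ send $\bit\big((xf(x)+x^{k+1})/p\big)$. Then the bits of any $(\frac12+\epsilon)p$ nodes determine $f$.
\end{thm}

\begin{proof}
Choose a real trigonometric polynomial $\Psi(u,v)$ with mean at least $\frac12-\frac\epsilon2$ that is bounded above by the indicator of $\bit(u)\ne\bit(v)$. If $c$ is small, then $p\ge c^{-2}$ is large compared with the degree of $\Psi$, and $k+1<p$.

Let $f\ne g$ have degree less than $k$. For every frequency $(a,b)\ne(0,0)$ of $\Psi$, the polynomial $(a+b)X^{k+1}+X(af+bg)$ is nonconstant. The Weil bound gives
\[
\E_x\Psi\left(\frac{xf(x)+x^{k+1}}p,\frac{xg(x)+x^{k+1}}p\right)\ge\frac12-\frac\epsilon2-O_\epsilon(c)>\frac12-\epsilon .
\]
So the messages for $f$ and $g$ differ at more than $(\frac12-\epsilon)p$ nodes.
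\end{proof}

\begin{remark}
The dimension here has the same order as in \cite{CSTW}, with a smaller constant. The gain is in the number of bits and of silent nodes.
\end{remark}

\section{No repair at constant rate}\label{sec:main}

In this section we prove the following theorem.

\begin{thm}\label{thm:main}
Fix an integer $B\ge1$ and $\rho\in(0,1]$. Let $\rho n\le k\le n$, let $p>n$ be prime, and let $\alpha_1,\dots,\alpha_n\in\Fp^*$ be distinct. For functions $\tau_i:\Fp\to\{0,1\}^B$, let $\mathcal L_s$ be the distribution of $(\tau_i(f(\alpha_i)))_{i\in[n]}$, where $f$ is uniform among the polynomials of degree less than $k$ with $f(0)=s$. Then
\[
\max_{\tau_1,\dots,\tau_n}\ \max_{s,s'\in\Fp}\ d_{\mathrm{TV}}(\mathcal L_s,\mathcal L_{s'})=(\theta_B+o(1))^k,
\]
where $o(1)$ tends to $0$ as $n\to\infty$, uniformly in $k$, $p$, and the evaluation points.
\end{thm}

\begin{cor}\label{cor:main}
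For all $B$ and $\rho>0$ there is $n_0$ such that no node of any $[n,k]_p$ RS code with $n\ge n_0$ and $k\ge\rho n$ can be repaired with $B$ bits per node.
\end{cor}

\begin{proof}
Translate the failed point to $0$. A repair scheme would give $d_{\mathrm{TV}}(\mathcal L_0,\mathcal L_1)=1$.
\end{proof}

We now set up the proof. Until Section~\ref{sec:finish}, $d\ge0$ is fixed, $p\ge k$ is prime, and $\alpha_1,\dots,\alpha_n\in\Fp$ are any distinct points. All constants may depend on $d$. ``Large $k$'' means large in terms of the constants already chosen, and it forces $p$ to be large. For $\phi=(\phi_1,\dots,\phi_n)$, define
\[
\Lambda(\phi)=\E_{\deg f<k}\prod_{i=1}^n\phi_i(f(\alpha_i)),\qquad\Lambda_0(\phi)=\prod_{i=1}^n\E_x\phi_i(x).
\]
Any $k$ values of $f$ are independent and uniform, so $\Lambda(\phi)=\Lambda_0(\phi)$ if at most $k$ of the $\phi_i$ are nonconstant. The core of the proof is the following statement, which we call $\mathbf U(d)$.

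\begin{thm}\label{thm:U}
For all $\eta,C>0$ there is $\delta>0$ such that the following holds for large $k$ and $n\le(1+d/2)k$. If $\phi_1,\dots,\phi_n$ are $1$-bounded and $\|\phi_i\|_{(d)}\le\delta$ for at least $\eta k$ indices $i$, then $|\Lambda(\phi)|\le e^{-Ck}$.
\end{thm}

Because $C$ is arbitrary, this bound survives summation over all $2^{Bn}$ values of the leakage. We first show that $\mathbf U(d)$ reduces $\Lambda$ to a short list of tuples of polynomials. We then use that description to prove $\mathbf U(d+1)$. The idea is that a failure of $\mathbf U(d+1)$ gives a set that grows under multiplication in a certain group, and this growth produces more tuples than Lemma~\ref{lem:LR} allows.

\subsection{Degenerate tuples of polynomials}

For $E\subseteq[n]$, let $Z_E=\prod_{i\in E}(X-\alpha_i)$. Let $P=(P_i)_{i\notin E}$ be a tuple with $P_i=\sum_{j=1}^da_{ij}x^j\in\cP_d$. Define linear functionals on $\Fp[X]$ by
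\[
\lambda_j(F)=\sum_{i\notin E}a_{ij}F(\alpha_i),\qquad\text{so that}\qquad\sum_{i\notin E}P_i(f(\alpha_i))=\sum_{j=1}^d\lambda_j(f^j).
\]

\begin{defi}
For $t\ge0$, let $\cD(E,t)$ be the set of tuples $P$ for which there is a nonzero polynomial $D$ of degree at most $t$ such that, for each $j\in[d]$, the functional $\lambda_j$ vanishes on all multiples of $Z_E^{d!}D$ of degree at most $j(k-1)-t$.
\end{defi}

These sets contain $0$ and increase with $t$. They have three further properties.
\begin{itemize}
\item[(D1)] $\cD(E,t)\pm\cD(E,t')\subseteq\cD(E,t+t')$. To see this, multiply the two polynomials $D$.
\item[(D2)] If $P\in\cD(E,t)$ and $\deg h<k$, then $\big(P_i(x+h(\alpha_i))-P_i(h(\alpha_i))\big)_{i\notin E}\in\cD(E,t)$. Indeed, the $j$th functional of this tuple is $F\mapsto\sum_{j'\ge j}\binom{j'}j\lambda_{j'}(Fh^{j'-j})$.
\item[(D3)] If $P\in\cD(E,t)$ and $E\subseteq E'$, then $(P_i)_{i\notin E'}\in\cD(E',t)$, since multiples of $Z_{E'}$ vanish at $\alpha_i$ for $i\in E'$.
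\end{itemize}

The next two lemmas say that degenerate tuples are rare, and that the other tuples have very small exponential sums.

\begin{lem}\label{lem:rare}
For all $\ell,\epsilon>0$ there is $\sigma>0$ such that the following holds for large $k$, $n\le(1+d/2)k$, and $|E|\le k/(4\,d!)$. If the sets $L_i\subseteq\cP_d$ have size at most $\ell$, then $|\cD(E,\sigma k)\cap\prod_{i\notin E}L_i|\le e^{\epsilon k}$.
\end{lem}

\begin{proof}
Take $\sigma\le1/10$, put $n'=n-|E|$, and fix $j\in[d]$. If $P\in\cD(E,\sigma k)$, then the vector $(a_{ij}Z_E(\alpha_i)^{d!}D(\alpha_i))_{i\notin E}$ is orthogonal to the evaluations of all polynomials of degree less than $k/2$. The dual of an RS code is an RS code with nonzero column multipliers. Hence
\[
N(\alpha_i)=D(\alpha_i)w_ia_{ij}\qquad(i\notin E)
\]
for a polynomial $N$ of degree less than $n'-k/2$, where the $w_i\ne0$ do not depend on $P$.

If $n'\le k/2$, then $N=0$. Otherwise Lemma~\ref{lem:LR} applies with $\rho=1/(d+2)$ when $\sigma$ is small. In both cases there are $k^{O(1)}$ possibilities for $N/D$. This function determines $a_{ij}$ except at the at most $\sigma k$ indices where $D$ vanishes. So there are at most $k^{O(1)}\sum_{r\le\sigma k}\binom nr\ell^r$ vectors $(a_{ij})_i$. For small $\sigma$, this is at most $e^{\epsilon k/d}$. Now multiply over $j$.
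\end{proof}

\begin{lem}\label{lem:bias}
For every $\sigma>0$ there is $c>0$ such that the following holds for large $k$ and $|E|\le k/(4\,d!)$. Let $\phi_i$ be $1$-bounded for $i\in E$, and let $\phi_i=\ep(P_i)$ for $i\notin E$. If $|\Lambda(\phi)|>p^{-ck}$, then $P\in\cD(E,\sigma k)$.
\end{lem}

\begin{proof}
Put $u=\lceil ck\rceil$ and $v=2^du$. For $j=d,d-1,\dots,0$ we construct an integer $t_j=O(u)$ and a nonzero polynomial $D_j$ of degree at most $t_j$ with the following property: for each $j'>j$, the functional $\lambda_{j'}$ vanishes on the multiples of $M_j:=Z_E^{d!/j!}D_j$ of degree at most $j'(k-1)-t_j$. The implied constants depend only on $d$, so for small $c$ the case $j=0$ proves the lemma. We start with $t_d=0$ and $D_d=1$.

Suppose that $t_j$ and $M=M_j$ are given, with $j\ge1$. Put $\kappa=k-t_j-\deg M$, which is at least $k/2$ for small $c$. Split the polynomials of degree less than $k$ into cosets $\{f+Mq:\deg q<\kappa\}$. On each coset the factors $\phi_i$ with $i\in E$ are constant. So is $\lambda_{j'}((f+Mq)^{j'})$ for $j'>j$, because $(f+Mq)^{j'}-f^{j'}$ is a multiple of $M$ of degree at most $j'(k-1)-t_j$. Hence, for some $f$,
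\[
\Big|\E_q\,\ep\Big(\sum_{j'\le j}\lambda_{j'}\big((f+Mq)^{j'}\big)\Big)\Big|>p^{-u}.
\]
The phase is a polynomial of degree at most $j$ in $q$, and its part of degree $j$ is $\lambda_j(M^jq^j)$. Differencing $j-1$ times by Cauchy--Schwarz, and using $p>d$, gives
\begin{equation}\label{eq:diff}
\Pr_{q_1,\dots,q_{j-1}}\big[\lambda_j(M^jq_1\cdots q_{j-1}q)=0\text{ whenever }\deg q<\kappa\big]>p^{-2^{j-1}u},
\end{equation}
where the $q_r$ are uniform of degree less than $\kappa$.

When the other variables are fixed, the event in \eqref{eq:diff} is a linear condition on $q_r$. Its probability therefore does not decrease if we restrict each $q_r$ in turn to a subspace. Restrict $q_r$ to $X^{e_r}\cdot\{\deg<v\}$, where $0\le e_r\le\kappa-v$. Some $q_r$ is then zero with probability at most $dp^{-v}<p^{-2^{j-1}u}$. So for every integer $0\le w\le(j-1)(\kappa-v)$ there is a nonzero polynomial $R_w$ of degree at most $(j-1)v$ with
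\[
\lambda_j(M^jX^wR_wq)=0\qquad\text{whenever }\deg q<\kappa .
\]
Select $O(1)$ values of $w$, including both endpoints, with gaps at most $\kappa/2$. Let $R$ be the product of their polynomials $R_w$. Then $\deg R=O(u)\le\kappa/2$, and $\lambda_j(M^jRX^a)=0$ for $w\le a<w+\kappa-\deg R$ and each selected $w$. These ranges cover $0\le a<j\kappa-(j-1)v-\deg R$. Thus $\lambda_j$ vanishes on all multiples of $M^jR$ of degree less than $j(k-t_j)-(j-1)v$.

Take $D_{j-1}=D_j^jR$ and $t_{j-1}=jt_j+jv+\deg R$. The conditions for $j'>j$ persist, since $M_j$ divides $M_{j-1}=M^jR$ and $t_{j-1}\ge t_j$.
\end{proof}

\subsection{Consequences of $\mathbf U(d)$}

We use a bounded decomposition of the kind introduced in \cite{TTV}.

\begin{lem}\label{lem:dec}
For every $\delta>0$ there is $M$ such that, for large $p$, every $1$-bounded $\phi$ can be written as $\phi=g+r$, where $g$ is $1$-bounded, $\|r\|_{(d)}\le\delta$, and $g=\sum_{P\in L}c_P\ep(P)$ for a set $L\subseteq\cP_d$ with
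\[
|L|\le M,\qquad\sum_{P\in L}|c_P|\le M,\qquad|c_P|\le|\wh\phi(P)|+2\delta .
\]
\end{lem}

\begin{proof}
Let $\Pi$ be the nearest-point projection of $\mathbb C$ onto the unit disc, and let $g_0=0$. As long as $\|\phi-g_t\|_{(d)}>\delta/2$, choose a unit multiple $\chi_t$ of some $\ep(P)$ with $\langle\phi-g_t,\chi_t\rangle>\delta/2$, and set $g_{t+1}=\Pi(g_t+\frac\delta2\chi_t)$. The map $\Pi$ is a contraction that fixes the values of $\phi$, so each step lowers $\|\phi-g_t\|_2^2$ by at least $\delta^2/4$. The process stops after $T\le4/\delta^2$ steps.

We have $g_T=F(\chi_0,\dots,\chi_{T-1})$, where $F$ is a continuous $1$-bounded function on the $T$-torus that depends only on $T$ and $\delta$. Replace $F$ by a Fej\'er mean within $\delta/2$ of it, which is still $1$-bounded, and call the resulting function $g$. Products of the $\chi_t$ and their conjugates are unit multiples of phases $\ep(P)$ with $P\in\cP_d$. This gives all the claims except the last. The last follows from the Weil bound, which gives $|c_P-\wh g(P)|\le Md/\sqrt p\le\delta$.
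\end{proof}

\begin{prop}\label{prop:list}
Assume $\mathbf U(d)$, and fix $C,\epsilon,\sigma>0$ and an integer $Q\ge1$. Let $k$ be large and $n\le(1+d/2)k$. Let $\phi_{i,y}$ be $1$-bounded for $i\in[n]$ and $y\in[Q]$, and write $\phi_{\mathbf y}=(\phi_{i,y_i})_i$ for $\mathbf y\in[Q]^n$. Then there is a family $\cF$ of at most $e^{\epsilon k}$ pairs $(E,P)$ such that, for all $\mathbf y$,
\begin{equation}\label{eq:list}
|\Lambda(\phi_{\mathbf y})-\Lambda_0(\phi_{\mathbf y})|\le e^{-Ck}+\sum_{(E,P)\in\cF}2^{|E|}\prod_{i\notin E}\big(|\wh{\phi_{i,y_i}}(P_i)|+\epsilon\big).
\end{equation}
In each pair, $|E|\le\epsilon k$, $P\in\cD(E,\sigma k)$, and $P$ has more than $k-|E|$ nonzero entries.
\end{prop}

\begin{proof}
Choose $\eta\le\min\{\epsilon,1/(4\,d!)\}$ so small that $[n]$ has at most $e^{\epsilon k/2}$ subsets of size at most $\eta k$. Choose $C'$ so that $4^{n+1}e^{-C'k}\le e^{-Ck}$. Let $\delta\le\epsilon/2$ satisfy $\delta^\eta\le e^{-C'}$ and be small enough for $\mathbf U(d)$ with parameters $\eta,C'$.

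Decompose every $\phi_{i,y}$ by Lemma~\ref{lem:dec}. Let $L_i$ be the union over $y$ of the resulting sets, so that $|L_i|\le QM$. Decrease $\sigma$ so that Lemma~\ref{lem:rare} holds with parameters $QM$ and $\epsilon/2$. Let $\cF$ consist of the pairs with $|E|\le\eta k$ and $P\in\cD(E,\sigma k)\cap\prod_{i\notin E}L_i$ such that $P$ has more than $k-|E|$ nonzero entries. Then $|\cF|\le e^{\epsilon k}$.

Fix $\mathbf y$ and expand the multilinear form $\Lambda-\Lambda_0$. Let $E$ denote the set of indices at which the part $r$ is chosen, and note that $|r|\le2$. If $|E|>\eta k$, then the $\Lambda$-term is at most $2^ne^{-C'k}$ by $\mathbf U(d)$, and the $\Lambda_0$-term is at most $\delta^{\eta k}$. These terms contribute at most $e^{-Ck}/2$ in total.

If $|E|\le\eta k$, expand the parts $g$ as well. We obtain terms indexed by pairs $(E,P)$, whose coefficients have total absolute value at most $(2M)^n$. If $P$ has at most $k-|E|$ nonzero entries, then at most $k$ functions are nonconstant, and the $\Lambda$-term cancels the $\Lambda_0$-term. Otherwise, before multiplication by its coefficient, the $\Lambda_0$-term is at most $2^n(d/\sqrt p)^{k/2}$ by the Weil bound. By Lemma~\ref{lem:bias}, the $\Lambda$-term is at most $2^np^{-ck}$ unless $(E,P)\in\cF$. Since $p\ge k$, all of these contribute at most $e^{-Ck}/2$ for large $k$.

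The $\Lambda$-terms with $(E,P)\in\cF$ remain. Each is at most $2^{|E|}$ times its coefficient, and the last bound of Lemma~\ref{lem:dec} gives \eqref{eq:list}.
\end{proof}

In the next statement it is important that $\gamma$ does not depend on $\sigma$.

\begin{cor}\label{cor:inv}
Assume $\mathbf U(d)$. For all $C,\eta>0$ there is $\gamma>0$ such that the following holds for every $\sigma>0$, large $k$, and $n\le(1+d/2)k$. If the $\phi_i$ are $1$-bounded and $|\Lambda(\phi)|\ge e^{-Ck}$, then there are $E$ with $|E|\le\eta k$ and $P\in\cD(E,\sigma k)$ such that $|\wh{\phi_i}(P_i)|\ge\gamma$ for all $i\notin E$.
\end{cor}

\begin{proof}
Choose $\gamma\le\min\{1,\eta\}/2$ so small that $2^n(2\gamma)^{\eta k/2}<e^{-(C+2)k}$. Apply Proposition~\ref{prop:list} with $C+1$ in place of $C$, with $\epsilon=\gamma$, and with $Q=1$. Treat $\Lambda_0$ as the contribution of one more pair $(\emptyset,0)$. Some pair then satisfies
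\[
\prod_{i\notin E}\big(|\wh{\phi_i}(P_i)|+\gamma\big)\ge e^{-(C+2)k}.
\]
Every factor is at most $2$, so fewer than $\eta k/2$ indices have $|\wh{\phi_i}(P_i)|<\gamma$. Add them to $E$ and use (D3).
\end{proof}

\subsection{Shifts and polynomial phases}

Let $G=\Fp\times\cP_d$, with the group law
\[
(h,P)(h',P')=\big(h+h',\ P(x)+P'(x+h)-P'(h)\big).
\]
This is a $p$-group, and $\pi(h,P)=h$ is a homomorphism onto $\Fp$. For $g=(h,P)$, define the unitary operator $T_g\phi(x)=\ep(-P(x))\phi(x+h)$. Then $T_gT_{g'}$ is a unit multiple of $T_{gg'}$. With $\Delta_h\phi(x)=\phi(x+h)\overline{\phi(x)}$, we have $\langle T_g\phi,\phi\rangle=\wh{\Delta_h\phi}(P)$. For $1$-bounded $\phi$, put
\[
\Gamma(\phi,\gamma)=\{g\in G:|\langle T_g\phi,\phi\rangle|\ge\gamma\}.
\]
By \eqref{eq:few}, this set has at most $2p/\gamma^2$ elements when $p$ is large. We first cut it into pieces whose powers are small.

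\begin{lem}\label{lem:cover}
For all $\gamma,\epsilon>0$ there is $K$ such that the following holds for large $p$. For $1$-bounded $\phi$, the set $\Gamma(\phi,\gamma)$ is the union of a remainder $\Gamma_0$ with $|\pi(\Gamma_0)|\le\epsilon p$ and at most $K$ pieces $\Omega$. The map $\pi$ is injective on each piece, and for all $j\ge1$,
\[
|(\Omega\Omega^{-1})^j|\le K^jp,\qquad|(\Omega\Omega^{-1})^j\cap\ker\pi|\le K^{j+2}.
\]
\end{lem}

\begin{proof}
Suppose that the part of $\Gamma(\phi,\gamma)$ not yet covered has a subset $\Omega'$ of size greater than $\epsilon p$ on which $\pi$ is injective. For suitable unit scalars $u_g$,
\[
\gamma^2|\Omega'|^2\le\Big\|\sum_{g\in\Omega'}u_gT_g\phi\Big\|_2^2\le\sum_{g,g'\in\Omega'}|\langle T_{g^{-1}g'}\phi,\phi\rangle| .
\]
So at least $\gamma^2|\Omega'|^2/2$ pairs have $g^{-1}g'\in\Gamma(\phi,\gamma^2/2)$, and this set has at most $8p/\gamma^4$ elements. By Cauchy--Schwarz, Theorem~\ref{thm:bsg} applies to $\Omega'$ with $c=\epsilon\gamma^8/32$.

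Take $\Omega=\Omega'\cap Hy$ as the next piece. Since $\Omega\Omega^{-1}\subseteq H^2$, we have $|\Omega|\ge p/K$ and $|(\Omega\Omega^{-1})^j|\le K^jp$ for a suitable $K=K(\gamma,\epsilon)$. The process ends after a bounded number of steps, and we enlarge $K$ to exceed this number.

Finally, fix $a\in\Omega$. The products $z\cdot ga^{-1}$ with $z\in(\Omega\Omega^{-1})^j\cap\ker\pi$ and $g\in\Omega$ are distinct, and they lie in $(\Omega\Omega^{-1})^{j+1}$. This gives the second bound.
\end{proof}

If many elements of a piece lie in a coset of a small subgroup, then $\phi$ correlates with a polynomial phase.

\begin{lem}\label{lem:coset}
Let $p>d+1$ and let $\phi$ be $1$-bounded. Suppose that $\Omega\subseteq\Gamma(\phi,\gamma)$ lies in a left coset $gH$ of a subgroup of order at most $p$, that $\pi$ is injective on $\Omega$, and that $|\Omega|\ge\epsilon p\ge2$. Then $\|\phi\|_{(d+1)}\ge\gamma\sqrt\epsilon$.
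\end{lem}

\begin{proof}
We have $\pi(H)=\Fp$, so $H$ is generated by an element $(1,P)$. Choose $R\in\cP_{d+1}$ with $R(x+1)-R(x)-R(1)=P(x)$. The map $h\mapsto g_h=(h,R(x+h)-R(x)-R(h))$ is a homomorphism, so its image is $H$.

Put $\psi=\ep(-R)\phi$ and $\chi=\ep(-R)\,T_g^{-1}\phi$. Then $|\langle T_{gg_h}\phi,\phi\rangle|=|\E_x\psi(x+h)\overline{\chi(x)}|$. By Parseval's identity,
\[
\epsilon\gamma^2\le\E_h\big|\E_x\psi(x+h)\overline{\chi(x)}\big|^2=\sum_{a\in\Fp}|\wh\psi(ax)|^2|\wh\chi(ax)|^2\le\|\phi\|_{(d+1)}^2 .\qedhere
\]
\end{proof}

In the absence of such cosets, dense subsets of a product of pieces grow exponentially. Tuples are multiplied coordinate by coordinate.

\begin{lem}\label{lem:growth}
For all $C,K>0$ there are $\epsilon>0$ and $m$ such that the following holds for large $p$ and every $s$. Let $\Omega_1,\dots,\Omega_s\subseteq G$ satisfy $|\Omega_i|\le p$ and $|\Omega_i\Omega_i^{-1}|\le Kp$. Suppose that every left coset of a subgroup of order at most $p$ contains fewer than $\epsilon p$ elements of each $\Omega_i$. If $\cB\subseteq\prod_i\Omega_i$ and $|\cB|\ge e^{-Cs}p^s$, then $|\cB^m|\ge e^{Cs}p^s$.
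\end{lem}

\begin{proof}
Put $\epsilon=(2e^C)^{-2}$, $L=\lceil e^{4C}\rceil$, and $m=\lceil2KL/\epsilon\rceil+1$. Call $x,x'\in G$ \emph{$i$-separated} if $x^{-1}x'\notin\Omega_i\Omega_i^{-1}$.

First let $Y_1,\dots,Y_{m-1}\subseteq\Omega_i$ each have at least $\epsilon p$ elements. The set $Y_j$ lies in a left coset of the subgroup generated by $Y_j^{-1}Y_j$, so this subgroup has order at least $p^2$. Theorem~\ref{thm:olson} gives
\[
|Y_1\cdots Y_{m-1}|\ge\min\{p^2,(m-1)\epsilon p/2\}\ge KLp .
\]
By a greedy choice, this product contains $L$ pairwise $i$-separated elements.

Next, view $\cB$ as the set of leaves of its tree of prefixes, and prune it as follows. For $i=s,s-1,\dots,1$, call a prefix of length $i-1$ \emph{rich} if it currently has at least $\epsilon p$ children. Keep either the leaves below the rich prefixes or the leaves below the others, whichever are more numerous, and call level $i$ rich in the first case. Later steps do not change the children of a surviving prefix of length $i-1$. If $b$ levels are not rich, counting the surviving leaves gives $2^{-s}|\cB|\le\epsilon^bp^s$. Hence $b\le s/2$.

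We now descend the pruned tree with $(m-1)$-tuples of prefixes, starting from the tuple of empty prefixes. At a rich level $i$, the first paragraph lets us extend each tuple in $L$ ways, so that the products of the $m-1$ new coordinates are pairwise $i$-separated. At any other level, we extend each tuple in one arbitrary way. Multiplying out the final tuples, we obtain at least $L^{s/2}\ge e^{2Cs}$ elements $x\in\cB^{m-1}$, any two of which are $i$-separated in some coordinate $i$. The sets $x\cB$ are then disjoint subsets of $\cB^m$, so $|\cB^m|\ge e^{2Cs}|\cB|$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:U}]
If $n\le k$, then $|\Lambda(\phi)|=|\Lambda_0(\phi)|\le\delta^{\eta k}$. This settles that case for every $d$, and it proves $\mathbf U(0)$. We assume $\mathbf U(d)$ and prove $\mathbf U(d+1)$. We may take $\eta\le1/4$ and $k<n\le(1+(d+1)/2)k$.

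\emph{Constants.} We choose these in the following order.
\begin{enumerate}
\item Put $\eta'=\min\{\eta/4,1/(8\,d!)\}$, and take $\gamma$ from Corollary~\ref{cor:inv} for $3C$ and $\eta'$.
\item Choose $\epsilon_0<1$ with $2^n\epsilon_0^{\eta'k}\le e^{-2Ck}/4$, and take $K$ from Lemma~\ref{lem:cover} for $\gamma$ and $\epsilon_0$.
\item Choose $C_1\ge4/\eta$ with $e^{-C_1\eta k/2}\le e^{-2Ck}(K+1)^{-n}/4$. Take $\epsilon$ and $m$ from Lemma~\ref{lem:growth} for $C_1$ and $K$, and put $\delta=\gamma\sqrt\epsilon/2$.
\item Choose $\sigma$ so that Lemma~\ref{lem:rare} holds with $4m\sigma$ in place of $\sigma$, with $\ell=K^{2m+2}$, and with the bound $e^k$.
\end{enumerate}
Since $n=O(k)$, none of these constants needs to depend on $k$. Suppose towards a contradiction that $|\Lambda(\phi)|>e^{-Ck}$, while $\|\phi_i\|_{(d+1)}\le\delta$ on a set $S_0$ of $\kappa=\lceil\eta k\rceil$ indices.

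\emph{Differencing.} Choose $A\subseteq[n]\setminus S_0$ of size $k-\kappa\ge k/2$, and let $U=Z_A\cdot\{\deg<\kappa\}$. The values of a uniform $h\in U$ at any $\kappa$ nodes outside $A$ are independent and uniform. Replacing $f$ by $f+h$ and applying Cauchy--Schwarz gives
\[
e^{-2Ck}<\E_{h\in U}\,\Lambda'\big((\Delta_{h(\alpha_i)}\phi_i)_{i\notin A}\big),
\]
where $\Lambda'$ is the form $\Lambda$ on the nodes outside $A$. There are at most $(1+d/2)k$ such nodes. From now on the sets $\cD(E,t)$ refer to them.

For at least an $e^{-2Ck}/2$ fraction of $h\in U$, the value of $\Lambda'$ has modulus at least $e^{-3Ck}$. For each such $h$, Corollary~\ref{cor:inv} provides a set $E_h$ of size at most $\eta'k$ and a tuple $P^h\in\cD(E_h,\sigma k)$ with
\[
g_i(h):=(h(\alpha_i),P^h_i)\in\Gamma(\phi_i,\gamma)\qquad(i\notin A\cup E_h).
\]

\emph{Passing to pieces.} Decompose each $\Gamma(\phi_i,\gamma)$ by Lemma~\ref{lem:cover}, with remainder $\Gamma_{i,0}$. The probability that $h(\alpha_i)\in\pi(\Gamma_{i,0})$ for at least $\eta'k$ indices $i\notin A$ is at most $2^n\epsilon_0^{\eta'k}\le e^{-2Ck}/4$. Discard those $h$. For the others, add all such indices to $E_h$, using (D3). Then $|E_h|\le2\eta'k$, and each $g_i(h)$ with $i\notin A\cup E_h$ lies in a piece.

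By the pigeonhole principle, at least $e^{-C_1\eta k/2}p^\kappa$ polynomials $h$ share the same set $E=E_h$ and the same piece $\Omega_i\ni g_i(h)$ for every $i\in J:=[n]\setminus(A\cup E)$. Put $S=S_0\setminus E$ and $s=|S|\ge\eta k/2$. At least $e^{-C_1s}p^s$ of these $h$ also share their values on $S_0\cap E$. Let $\cA\subseteq\prod_{i\in J}\Omega_i$ be the set of their tuples $(g_i(h))_{i\in J}$. Fix $a\in\cA$ and put $\cB=\cA a^{-1}$.

\emph{The set $\cB^m$ is large.} An element of $U$ is determined by its values on $S_0$. So the projection of $\cB$ to the coordinates in $S$ has at least $e^{-C_1s}p^s$ elements, and it lies in $\prod_{i\in S}\Omega_ia_i^{-1}$. Right translation takes left cosets to left cosets of conjugate subgroups. Thus, by Lemma~\ref{lem:coset} and the choice of $\delta$, the sets $\Omega_ia_i^{-1}$ with $i\in S$ satisfy the hypotheses of Lemma~\ref{lem:growth}. We conclude that
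\begin{equation}\label{eq:large}
|\cB^m|\ge e^{C_1s}p^s\ge e^{2k}p^s .
\end{equation}

\emph{The set $\cB^m$ is small.} Let $\cG(t)$ be the set of tuples $((h(\alpha_i),P_i))_{i\in J}$ with $h\in U$ and $P\in\cD(E,t)$. By (D1) and (D2), we have $\cG(t)\cG(t')\subseteq\cG(t+t')$ and $\cG(t)^{-1}=\cG(t)$. Therefore $\cB^m\subseteq\cG(2m\sigma k)$.

For $x\in\cB^m$, the vector $(\pi(x_i))_{i\in J}$ comes from an element of $U$ that vanishes on $S_0\cap E$. So it takes at most $p^s$ values. If $x,x'\in\cB^m$ give the same vector, then $x^{-1}x'=((0,P_i))_{i\in J}$, where
\[
P\in\cD(E,4m\sigma k),\qquad(0,P_i)\in(\Omega_i\Omega_i^{-1})^{2m}\cap\ker\pi .
\]
By Lemma~\ref{lem:cover}, each $P_i$ lies in a fixed set of size at most $K^{2m+2}$. Since $|E|\le k/(4\,d!)$, Lemma~\ref{lem:rare} leaves at most $e^k$ choices for $P$. Hence $|\cB^m|\le e^kp^s$, which contradicts \eqref{eq:large}.
\end{proof}

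\subsection{The optimal exponent}\label{sec:finish}

Put $Q=2^B$. The constant $\theta_B$ enters through the following estimate.

\begin{lem}\label{lem:theta}
For $\tau:\Fp\to[Q]$, let $\phi_y$ be the indicator of $\tau^{-1}(y)$. For every nonzero $P\in\cP_d$, we have $\sum_y|\wh{\phi_y}(P)|\le\theta_B+o(1)$ as $p\to\infty$, uniformly in $\tau$ and $P$.
\end{lem}

\begin{proof}
For suitable unit scalars $u_y$, the sum equals $\E_x\operatorname{Re}\big(u_{\tau(x)}\ep(-P(x))\big)$. This is at most $\E_xF(P(x)/p)$, where $F(t)=\max_y\operatorname{Re}(u_y\ee(-t))$. The function $F$ is $2\pi$-Lipschitz, so Fej\'er approximation and the Weil bound show that this average is $\int_0^1F+o(1)$. Let the points $u_y$ cut the circle into arcs of normalized lengths $l_1,\dots,l_Q$. Then $\int_0^1F=\frac1\pi\sum_y\sin(\pi l_y)\le\theta_B$ by concavity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
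\emph{Upper bound.} Identify $\{0,1\}^B$ with $[Q]$, and fix the secret $s$. Write $f=s+Xg$, where $g$ is uniform of degree less than $k'=k-1$. Fix $d=d(\rho)$ with $n\le(1+d/2)k'$. Let $\phi_{i,y}(x)$ be the indicator of $\tau_i(s+\alpha_ix)=y$. With $\Lambda$ taken in dimension $k'$, we have $\mathcal L_s(\mathbf y)=\Lambda(\phi_{\mathbf y})$. The distribution $\mathbf y\mapsto\Lambda_0(\phi_{\mathbf y})$ does not depend on $s$.

Let $\epsilon>0$ satisfy $\theta_B+(Q+1)\epsilon<1$, and choose $C$ with $Q^ne^{-Ck'}\le\theta_B^{k'}$. By Theorem~\ref{thm:U}, we may apply Proposition~\ref{prop:list} with $\sigma=1$. Sum \eqref{eq:list} over $\mathbf y$. For each pair $(E,P)$ the sum factors over the indices $i$. An index in $E$ contributes $2Q$, and an index with $P_i=0$ contributes $1+Q\epsilon$. By Lemma~\ref{lem:theta}, an index with $P_i\ne0$ contributes at most $\theta_B+(Q+1)\epsilon$, and there are at least $(1-\epsilon)k'$ such indices. Hence
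\[
\sum_{\mathbf y}|\Lambda(\phi_{\mathbf y})-\Lambda_0(\phi_{\mathbf y})|\le\theta_B^{k'}+(2eQ)^{\epsilon k'}(1+Q\epsilon)^n\big(\theta_B+(Q+1)\epsilon\big)^{(1-\epsilon)k'} .
\]
Since $\epsilon$ is arbitrary and $n=O(k)$, every $\mathcal L_s$ is within $(\theta_B+o(1))^k$ of the same distribution.

\emph{Lower bound.} We use a $Q$-ary form of the parity-of-parities attack \cite{MNPSW}. Write $f(0)=\sum_{i\le k}\lambda_if(\alpha_i)$, where all $\lambda_i$ are nonzero. Represent $\Fp$ by $\{0,\dots,p-1\}$ and put $\chi(x)=\ee(\lfloor Qx/p\rfloor/Q)$. This function takes at most $Q$ values, and $|\E_x\chi(x)\ep(-x)|=\theta_B+o(1)$. Let party $i\le k$ leak $\chi(\lambda_if(\alpha_i))$, and let $\mu(s)$ be the expected product of these $k$ values when the secret is $s$. For uniform $s$, the elements $\lambda_if(\alpha_i)$ are independent and uniform, and their sum is $s$. Thus
\[
\big|\E_s(\mu(s)-\mu(0))\ep(-s)\big|=\big|\E_x\chi(x)\ep(-x)\big|^k=(\theta_B+o(1))^k .
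\]
Since $|\mu(s)-\mu(0)|\le2\,d_{\mathrm{TV}}(\mathcal L_s,\mathcal L_0)$, some $s$ attains the required distance.
\end{proof}

\section{Summary and Open Problems}\label{sec:summary}

Over prime fields, one bit from each of $O(\log p)$ nodes repairs an explicit RS code of any fixed dimension. No constant number of bits per node repairs a long RS code of constant rate. At such rates Shamir's SSS is leakage resilient, and the exponent of the best attack is $\theta_B$. Two questions are not settled here.
\begin{enumerate}
\item For full-length codes, the largest dimension that can be repaired with a constant number of bits per node is now known to be $\Omega(p/\log p)$ and $o(p)$. We have not tracked how the constants in Theorem~\ref{thm:U} depend on $d$, so we give no explicit rate of decay. Is $p/\log p$ the right order?
\item Explicit schemes for full-length codes still stop at dimension $O(\sqrt p)$. Is there one of dimension $\Omega(p/\log p)$, as asked in \cite{CSTW}?
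\end{enumerate}

\appendix
\section{Appendix}
\subsection{Proof of Lemma \ref{lem:LR}}\label{app}

We find one differential equation satisfied by all the rational functions in question, and then count them. The interpolation step is the hidden-derivative argument of \cite{BCPZZ}. The counting step uses the following bound \cite{RBG}: over any field, $M$ polynomials of degree at most $b$ in $v$ variables have at most $\binom{Mb+v}{v}$ zero patterns.

\begin{proof}
\emph{Interpolation.} Put $\nu=\rho/6$. Choose $r\ge2$ with $\nu^3(r+1)>8\ell(er)^{1/(1+\nu)}$, and put
\[
H=\sum_{j=1}^{r-1}\frac1j,\qquad\omega=\frac{(1+\nu)r}{H}.
\]
Let $m$ be a large constant. We look for $\Phi\in\Fp[X,Y_0,\dots,Y_r]$ in the span of the monomials $X^aY_0^{b_0}\cdots Y_r^{b_r}$ with
\[
a\le\nu mn,\qquad b_0,b_1\le\nu m,\qquad\sum_{j\ge2}b_j\le(1+2\nu)m,\qquad\sum_{j\ge2}(j-1)b_j\le\omega m .
\]
Let $V(w)$ be the volume of the simplex $\{z\in\mathbb R_{\ge0}^{r-1}:\sum_jjz_j\le w\}$. On the simplex with $w=\omega$, the mean of $\sum_jz_j$ is $\omega H/r=1+\nu$. By Markov's inequality, at least a $\nu/2$ fraction of it has $\sum_jz_j\le1+2\nu$. So, as $m\to\infty$, the number of monomials is at least
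\begin{equation}\label{eq:unknowns}
(1-o(1))\,\tfrac12\nu^4\,n\,m^{r+2}\,V(\omega).
\end{equation}

For each $i$ and each $c\in L_i$, we require that the substitution
\[
X=\alpha_i+T,\qquad Y_0=c-\sum_{j=1}^r(-T)^jY_j+T^{r+1}W
\]
makes $\Phi$ divisible by $T^m$ in $\Fp[T,W,Y_1,\dots,Y_r]$. Consider a monomial of $T$-degree less than $m$ that can appear after the substitution. Its $W$-degree is less than $m/(r+1)$, and its $Y_1$-degree is at most $2\nu m$. Its exponents satisfy $\sum_{j\ge2}(j-1)b_j\le(\omega+1)m$, because each new factor $Y_j$ comes with $T^j$. The total number of linear conditions is therefore at most
\begin{equation}\label{eq:conditions}
(1+o(1))\,\ell n\,\frac{2\nu}{r+1}\,m^{r+2}\,V(\omega+1).
\end{equation}
We have $V(\omega+1)/V(\omega)=(1+1/\omega)^{r-1}\le e^{H/(1+\nu)}\le(er)^{1/(1+\nu)}$. By the choice of $r$, \eqref{eq:unknowns} exceeds \eqref{eq:conditions} for some $m=m(\rho,\ell)$. Thus a nonzero $\Phi$ exists. Its total degree in the $Y_j$ is at most $\Delta=\lfloor(1+4\nu)m\rfloor$. We take $n>r+\Delta$, so that $p>r+\Delta$.

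Let $y=N/D$ be as in the lemma, and let $y^{[j]}=y^{(j)}/j!$. If $D(\alpha_i)\ne0$, then $c=y(\alpha_i)$ lies in $L_i$, and Taylor's formula gives
\[
c\equiv\sum_{j=0}^r(-T)^jy^{[j]}(\alpha_i+T)\pmod{T^{r+1}} .
\]
Hence $\Phi(X,y,y^{[1]},\dots,y^{[r]})$ vanishes to order at least $m$ at each of at least $(1-\sigma)n$ points. After multiplication by $D^{(r+1)\Delta}$, it is a polynomial of degree at most
\[
\nu mn+\Delta\big((1-\rho)n+(r+1)\sigma n\big)\le(1-\nu)mn+(r+1)\Delta\sigma n .
\]
For small $\sigma<\rho/2$, this is less than $(1-\sigma)mn$, so the polynomial is zero. Rescaling the variables, we may assume that $\Phi[y]:=\Phi(X,y,y',\dots,y^{(r)})=0$ for all such $y$.

\emph{Counting.} Starting from $\Phi_0=\Phi$, obtain $\Phi_{v+1}$ by differentiating $\Phi_v$ with respect to the variable $Y_j$ of highest index that occurs in it. Since $p>\Delta$, we reach a nonzero polynomial in $X$ alone within $\Delta$ steps. So for each $y$ there is $v$ with $\Phi_v[y]=0$ and $\Phi_{v+1}[y]\ne0$. Divide the nonzero functions $y$ into $O(n^2)$ classes according to $v$ and the degrees $a,b$ of the numerator and denominator in lowest terms. It suffices to bound each class.

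Fix a class, let $Y_j$ be the highest variable in $\Phi_v$, and put $S=\Phi_{v+1}$. Choose a point $\beta$ in the algebraic closure of $\Fp$ at which every $y$ in the class is regular and $S[y]$ is nonzero. Put $z=(y(\beta),\dots,y^{(j)}(\beta))$. Differentiating $\Phi_v[y]=0$ shows that $d/dX$ acts on functions of $X,y,\dots,y^{(j)}$ as the derivation
\[
\partial=\partial_0-\frac{\partial_0\Phi_v}{S}\,\frac{\partial}{\partial Y_j},\qquad\text{where}\quad\partial_0=\frac{\partial}{\partial X}+\sum_{u<j}Y_{u+1}\frac{\partial}{\partial Y_u}.
\]
The operator $S\partial$ maps polynomials to polynomials and raises the $Y$-degree by at most $\Delta$. By induction, $\partial^tY_0=R_t/S^{2t}$ for a polynomial $R_t$ of $Y$-degree at most $1+2t\Delta$. Since $n\le p$, the first $n$ Taylor coefficients of $y$ at $\beta$, multiplied by $S(\beta,z)^{2n}$, are therefore fixed polynomials in $z$ of degree $O(n)$.

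Consider the linear system
\[
\tilde N\equiv\tilde Dy\pmod{(X-\beta)^{a+b+1}},\qquad\deg\tilde N\le a,\quad\deg\tilde D\le b .
\]
It has $a+b+1\le n$ equations in $a+b+2$ unknowns. Every solution satisfies $\tilde N=\tilde Dy$ exactly, by comparing degrees after clearing the denominator of $y$. So the solutions are the scalar multiples of the reduced numerator and denominator of $y$. After we clear the denominators $S(\beta,z)^{2n}$, the signed maximal minors of the system give a nonzero solution $(N_z,D_z)$. Its coefficients are fixed polynomials in $z$ of degree $O(n^2)$.

We have $y(\alpha_i)=c$ if and only if $N_z(\alpha_i)-cD_z(\alpha_i)=0$. As $i$ and $c\in L_i$ vary, these are at most $\ell n$ polynomials of degree $O(n^2)$ in at most $r+1$ variables, so they have $n^{O(1)}$ zero patterns. Two functions in the class with the same pattern agree at no fewer than $(1-\sigma)n>a+b$ points, and hence are equal. Thus each class has $n^{O(1)}$ members.
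\end{proof}

\end{document}
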